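\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\bf R}}\def\Z{{\bf Z}}\def\N{{\bf N}}\def\F{{\bf F}}
\def\P{{\mathcal P}}\def\L{{\mathcal L}}\def\X{{\mathcal X}}
\def\Sg{\Sigma}\def\Om{\Omega}\def\ga{\gamma}\def\ep{\epsilon}

\title[Degenerate closed characteristics in potential wells]{Multiplicity and stability of degenerate closed characteristics in potential wells without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the energy hypersurface of a classical mechanical system over a compact potential well of dimension $n$. No convexity, symmetry, topological or index condition is imposed. Closed characteristics may have any nullity, provided their linearized Poincar\'e maps have no Jordan block at a root of unity. We prove that there are at least $[n/2]+1$ closed characteristics and at least $\min\{n,3\}$ brake orbits, and that two brake orbits are irrationally elliptic if there are only finitely many. Seifert's bound of $n$ brake orbits holds when no multiplier is a root of unity of even order. The main tool is a product on the cohomology of the free path space, which carries information from a common index jump back to action zero.
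\end{abstract}

\maketitle

\section{Introduction and main results}

This paper has two purposes. One is to obtain multiplicity and stability results for closed characteristics which require neither an index condition nor non-degeneracy, within the class of mechanical hypersurfaces. The other is to apply the same method to Seifert's problem on brake orbits.

Let $M$ be a smooth Riemannian manifold of dimension $n\ge2$ and let $V$ be a smooth function on $M$ having $0$ as a regular value. A {\it potential well} is a compact connected component $\Om$ of $\{V\le0\}$ with $\partial\Om\ne\emptyset$. Its energy hypersurface is
$$\Sg=\{(q,p)\in T^*M\mid q\in\Om,\ \tfrac12|p|^2+V(q)=0\}.$$
The closed characteristics on $\Sg$ correspond to the periodic solutions in $\Om$ of
\begin{equation}\label{1.1}
\nabla\dot y=-\nabla V(y),\qquad \tfrac12|\dot y|^2+V(y)=0.
\end{equation}
They are {\it geometrically distinct} if their images in $\Sg$ differ. A {\it brake orbit} is a periodic solution whose velocity vanishes somewhere. It oscillates between two distinct points of $\partial\Om$. For a prime closed characteristic $y$, let $P_y\in{\rm Sp}(2n-2)$ be the linearized Poincar\'e map in $\Sg$, and call its eigenvalues the {\it multipliers} of $y$. We say that $y$ is {\it irrationally elliptic} if $P_y$ is diagonalizable, all multipliers have modulus one, and none is a root of unity.

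It is conjectured that every compact star-shaped hypersurface in $\R^{2n}$ has $n$ closed characteristics. Y. Long and C. Zhu \cite{LoZ} obtained $[n/2]+1$ in the strictly convex case by their common index jump theorem. E. \c Cineli, V. Ginzburg and B. G\"urel \cite{CGG1} obtained $n$ under dynamical convexity, and in \cite{CGG2} they found two irrationally elliptic ones when the total number is finite. H. Duan, H. Liu, Y. Long and W. Wang \cite{DLLW} replaced convexity by a much weaker index condition, but required all iterates to be non-degenerate. See also \cite{FZ}.

The mechanical problem is older. In 1948 H. Seifert \cite{Sei} found one brake orbit in a well homeomorphic to a ball and suggested that there should be $n$. Existence in every well is due to S. Bolotin \cite{Bol}. C. Liu and D. Zhang \cite{LiZ} proved the bound $n$ in the even convex case. For balls, R. Giamb\`o, F. Giannoni and P. Piccione found two brake orbits in \cite{GGP1}, and they announce $n$ in the preprint \cite{GGP2}, which is not used here. Most recently, for reversible hypersurfaces satisfying a form of dynamical convexity, R. Gao and X. Li \cite{GL1,GL2} proved the bound $\min\{n,3\}$, the bound $n$ in the non-degenerate case, and the existence of two irrationally elliptic brake orbits in the finite case.

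We shall need only the following condition.

\begin{definition}
A prime closed characteristic $y$ is {\it non-parabolic} if every multiplier of $y$ which is a root of unity is a semisimple eigenvalue of $P_y$.
\end{definition}

This holds if all iterates of $y$ are non-degenerate. It also allows resonances of any order and multiplicity, for instance $P_y=I$.

\begin{theorem}\label{T2}
Suppose that all prime closed characteristics on the energy hypersurface $\Sg$ of an $n$-dimensional potential well are non-parabolic. Then $\Sg$ carries at least $[n/2]+1$ geometrically distinct closed characteristics. If their number is finite, at least two of them are irrationally elliptic.
\end{theorem}

The proof depends on the next theorem, in which nothing is assumed about the closed characteristics that are not brake orbits. The index $i(y)$ is the Morse index of the free-period action defined in Section 2.

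\begin{theorem}\label{T3}
Suppose that an $n$-dimensional potential well $\Om$ contains only finitely many brake orbits, all of them non-parabolic. Then the following hold.

{\rm(i)} $\Om$ has the mod $2$ cohomology of a point.

{\rm(ii)} Every prime brake orbit $x$ with $\det(P_x-I)\neq0$ has $i(x)\ge n+1$.

{\rm(iii)} There are at least $\min\{n,3\}$ brake orbits, and at least two of them are irrationally elliptic.

{\rm(iv)} There are at least $n$ brake orbits, provided that for each brake orbit either no multiplier is a root of unity of even order, or the multipliers which are roots of unity have total multiplicity at most two.
\end{theorem}

The argument has three steps. Let $R_t$ be the cohomology, in characteristic two, of the space of all paths relative to the paths of action less than $t$.

{\bf Step A.} At a common index jump, $R_t$ is detected by critical points of the lowest possible index. This uses convexity in the velocity only.

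{\bf Step B.} Cutting a path in two defines a product $R_a\otimes R_b\to R_{a+b}$. By Step A, a suitable class at a very large jump acts injectively at a smaller jump. An equivariant form of the product shows that injectivity survives when the action is halved. Repeated halving reaches the bottom of the filtration, and gives $\dim R_t=1$ for every $t>0$.

{\bf Step C.} Two opposite jumps then produce the elliptic orbits. One of them has the largest possible index at a jump. Smith theory on the loop space shows that many other orbits are needed to reach this index.

\begin{remark}
(1) These theorems do not settle either conjecture. The bounds in Theorems \ref{T2} and \ref{T3}(iii) are smaller than $n$ for large $n$, and we have not been able to remove the non-parabolic condition. The inequality (\ref{4.5}) below can fail without it, for example when a transverse Jacobi equation is $\ddot v=0$.

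(2) Several ideas are borrowed. Combining Smith theory with a bound on the length of bars is due to E. Shelukhin \cite{She}. Its use to prove that a filtered homology has rank one comes from \cite{CGG1}, and from \cite{GL1} for brake orbits. Our product is a free-path analogue of the product of M. Goresky and N. Hingston \cite{GoH}, and Lemma \ref{L31} is modelled on their level products. The equivariant product is inspired by \cite{Sed}. Opposite jumps are used as in \cite{DLLW}. Lemma \ref{L61} and the passage from rank one to Theorem \ref{T3}(iii) adapt arguments of \cite{GL2}. The new ingredient is the descent in Step B.
\end{remark}

We write $[a]$ for the integer part of $a$, and $\|a\|$ for its distance to $\Z$. We put $((a))=a-[a]-\frac12$ for $a\notin\Z$ and $((a))=0$ for $a\in\Z$. Section 2 contains the variational setting, Section 3 the product, and Section 4 the common index jumps. Rank one is proved in Section 5, and the two theorems in Section 6.

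\section{The variational setting}

Changing the data outside $\Om$, we assume that $M=\Om\cup(\partial\Om\times[0,\infty))$, that $V>0$ and $dV\ne0$ outside $\Om$, and that far out the metric is a product and $V$ is the second coordinate. Fix $\delta>0$ with $|\nabla V|\ge\delta$ on $\{V\ge-\delta\}$. Put
$$\P=H^1([0,1],M)\times(0,\infty),\qquad \L=H^1(\R/\Z,M)\times(0,\infty),$$
and let $\X$ be either space. It is complete for the product of the $H^1$ metric and $(d\log\tau)^2$. We identify $(z,\tau)$ with the curve $\ga(t)=z(t/\tau)$ and define
$$S(\ga)=\int_0^\tau\Big(\frac12|\dot\ga|^2-V(\ga)\Big)dt,\qquad \X^t=\{S<t\}.$$
The critical points of $S$ on $\L$ are the periodic solutions of (\ref{1.1}). Those on $\P$ are the solutions of (\ref{1.1}) with zero velocity at both ends, and are called {\it chords}. At a critical point $S=\int|\dot\ga|^2dt>0$. If $x$ is a brake orbit with $\dot x(0)=0$ and minimal period $2\tau$, its chords are
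$$x_+^k=x|_{[0,k\tau]},\qquad x_-^k=x|_{[\tau,(k+1)\tau]},\qquad k\in\N.$$
They have action $ka_x$, where $a_x=S(x)/2$. Iterated loops are written $y^k$, without a sign.

From now on the number of brake orbits is finite. Whenever $\L$ is used, the number of all prime closed characteristics is finite too. Set
$$R_t=H^*(\P,\P^t;\F),\qquad L_t=H^*(\L,\L^t;\F_p),\qquad t>0,$$
where $\F$ is an algebraic closure of $\F_2$ and $p$ is a prime. There are natural maps $R_s\to R_t$ and $L_s\to L_t$ for $s>t$.

\begin{lemma}\label{L21}
Let $f\le0$ be a smooth function on $M$ which is constant outside a compact set. Then $S_f(\ga)=S(\ga)+f(\ga(0))$ satisfies the Palais--Smale condition on $\X$ at positive levels.
\end{lemma}

\begin{proof}
Write $S=E-U$, where $E$ and $U$ are the kinetic and potential integrals. The derivative in $\log\tau$ is $-(E+U)$. Hence along a Palais--Smale sequence $E$ and $U$ are bounded, and eventually $U\le-c<0$. So $\tau$ is bounded away from zero and the curves meet $\Om$.

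The variation $\nabla V(z)$ has norm $O(1+\sqrt\tau)$, and the derivative of $S_f$ along it is $-\int|\nabla V|^2dt+O(1)$. Thus the time $\tau_1$ spent in $\{V\ge-\delta\}$ is $O(1+\sqrt\tau)$. The length travelled there is $O(\sqrt{\tau_1})$, which bounds $\max V(\ga)$ from above. Therefore
$$-U\ge\delta(\tau-\tau_1)-O(\tau_1^{3/2}),$$
and $\tau$ is bounded. The curves are then bounded in $H^1$ and stay in a compact set. A subsequence converges by the usual argument for fixed time.
\end{proof}

The critical values are discrete, so $R_t=R_{t-\ep}$ for small $\ep>0$. We write $t+$ for $t+\ep$ with $\ep>0$ small.

\begin{lemma}\label{L22}
There is $C>0$ such that $R_{t+C}\to R_t$ and $L_{t+C}\to L_t$ vanish for all $t>0$.
\end{lemma}

\begin{proof}
Since $\Om$ is connected and has boundary, it admits a function without critical points. So we can choose $f$ as in Lemma \ref{L21} with $|\nabla f|>2\max_\Om\sqrt{-2V}$ on $\Om$. Let $-C\le f\le0$. A critical point of $S_f$ would solve (\ref{1.1}), hence lie in $\Om$, and satisfy $|\nabla f(\ga(0))|\le|\dot\ga(0)|+|\dot\ga(\tau)|$. This is impossible. Thus $H^*(\X,\{S_f<t\})=0$, and it remains to note that $\X^t\subset\{S_f<t\}\subset\X^{t+C}$.
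\end{proof}

\begin{lemma}\label{L23}
We have $H^*(\X,\X^0)=0$. For small $t>0$, restriction to the constant curves gives an isomorphism $H^*(\X^t,\X^0)\cong H^*(M,M\setminus\Om)$. In particular
\begin{equation}\label{2.1}
R_t\cong H^{*-1}(\Om,\partial\Om;\F)\qquad\text{for }0<t\le a_{\min}:=\min_xa_x,
\end{equation}
as modules over $H^*(M)$, which acts through evaluation.
\end{lemma}

\begin{proof}
Put $k(z)=\frac12\int_0^1|z'|^2$ and $u(z)=\int_0^1V(z)$, so that $S=k/\tau-\tau u$. On the open sets $\X^0$ and $\X^t$, the projection forgetting $\tau$ has intervals as fibres. So we may replace them by
$$O=\{u>0\},\qquad O_t=\{-4ku<t^2\}.$$

Consider a family of curves parametrized by a disc, with boundary in $O$. Cover the disc by finitely many small open sets, and assign to them disjoint parameter intervals of very small total length. After a reparametrization, the curves are constant on these intervals. Over each open set, insert in the corresponding interval an excursion to a far point of the end of $M$ and back. Shorten it to nothing near the boundary of the open set, in such a way that one full excursion remains at every point of the disc. Since $V$ is bounded below, growing these excursions keeps the boundary of the disc in $O$. Since $V\to\infty$ on the end, the final family lies in $O$. This proves the first claim.

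Let $B_t(\eta)=O_t\cap\{u>-\eta\}$, with $t\le1$ and $\eta$ small. Suppose that $z\in B_t(\eta)$ and $u(z)\le0$, and let $\mu$ be the measure of $\{V(z)\ge-\delta\}$. As in Lemma \ref{L21}, $\eta\ge\delta(1-\mu)-c_1k^{1/2}\mu^{3/2}$. Hence $\mu\ge c_2(1+k)^{-1/3}$. Move $z$ pointwise by the flow of $\nabla V$. Then
$$\dot u\ge c_3(1+k)^{-1/3},\qquad |\dot k|\le c_4k,\qquad |u|(1+k)^{1/3}\le2\eta^{2/3}.$$
For small $\eta$, and as long as $u\le0$, the function $-ku$ does not increase and $-u(1+k)^{1/3}$ decreases at rate at least $c_3/2$. The flow therefore preserves $B_t(\eta)$ and $O$, and carries the first set into the second. So we may replace $O$ by $B_t(\eta)$.

Let $Z=O_t\cap\{u<-\eta/2\}$. By excision, the pair $(Z,Z\cap B_t(\eta))$ computes the group in question. If $t$ is small compared with $\eta$, all curves in $Z$ are short, and $z\mapsto z(0)$ maps this pair to $(M,\{V>-2\eta\})$. On constant curves this map is a homology isomorphism. Its composition with the inclusion of the constant curves in $(O_{2t},B_{2t}(2\eta))$ is homotopic to the inclusion of $(Z,Z\cap B_t(\eta))$, by geodesic contraction to $z(0)$. The latter inclusion is a homology isomorphism, because $[t,2t]$ contains no critical value. This proves the second claim.
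\end{proof}

For a chord $c$, let $i(c)$ and $\nu(c)$ be its Morse index and nullity, and let $C^*(c)=H^*(\P^{S(c)}\cup\{c\},\P^{S(c)})$. For a loop we use the whole critical circle in place of $\{c\}$, and the nullity is taken normally to that circle. We use the splitting lemma and the shifting theorem of Gromoll and Meyer \cite{GrM,Cha}. In a suitable chart around $c$,
\begin{equation}\label{2.2}
S=S(c)-|v_-|^2+|v_+|^2+\phi_c(v_0),
\end{equation}
and $C^*(c)$ is the critical module of $\phi_c$ shifted by $i(c)$. It is finite dimensional and lies in degrees $[i(c),i(c)+\nu(c)]$. We have $C^{i(c)}(c)\ne0$ exactly when $\phi_c$ has a strict local minimum. Then $\dim C^*(c)=1$, and we call $c$ {\it minimal}. For a critical circle the degrees lie in $[i,i+\nu+1]$. At a critical value $t$ there is an exact triangle
\begin{equation}\label{2.3}
R_{t+}\longrightarrow R_t\longrightarrow\bigoplus_{S(c)=t}C^*(c)\stackrel{+1}{\longrightarrow}R_{t+},
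\end{equation}
and similarly for $L_t$.

Fix an even integer $K$ divisible by the orders of all multipliers which are roots of unity. Let $\ga\mapsto\bar\ga$ be time reversal on $\P$. Taking first halves identifies its fixed set with $\P$ and halves the action. It exchanges $x_+^k$ and $x_-^k$ for odd $k$, and it fixes $x_\pm^{2k}$, whose first half is $x_\pm^k$.

\begin{lemma}\label{L24}
{\rm(i)} If $l$ divides $k$, the function $\phi$ of $x^l_\pm$ is a positive multiple of the restriction of that of $x_\pm^k$ to a subspace. Consequently $C^{*+i(x_\pm^k)}(x_\pm^k)$ depends only on $x$, the sign and $\gcd(k,K)$.

{\rm(ii)} $\dim C^*(x_\pm^k)\le\dim C^*(x_\pm^{2k})$, and these dimensions have the same parity. Also $\dim C^*(x_+^k)\equiv\dim C^*(x_-^k)$ mod $2$.

{\rm(iii)} $\dim R_t$ and $\dim L_t$ are bounded in $t$.
\end{lemma}

\begin{proof}
Reflect variations to obtain variations of loops. In an exponential chart, the iterated variations of $x^l_\pm$ form the fixed subspace of a finite group which preserves $S$. Perform the Lyapunov--Schmidt reduction with $L^2$-orthogonal complements. By uniqueness in the implicit function theorem it respects this subspace. This gives the first claim of (i). The second follows because the nullities agree for $l=\gcd(k,K)$.

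Part (ii) is the Smith inequality together with the congruence of Euler characteristics, applied to the reduced functions. For its last claim, halve until the iterate is odd.

The argument for (i) also bounds the critical modules of iterated loops. By Lemma \ref{L22}, $R_t$ injects into $H^*(\P^{t+C},\P^t)$, and $[t,t+C)$ contains the actions of boundedly many chords. The same applies to $L_t$. This proves (iii).
\end{proof}

Let $E_t=H^*_{\Z_2}(\P,\P^t;\F)$, a module over $\F[w]$ with $\deg w=1$. Let $A_t=H^*_{S^1}(\L,\L^t;\F_p)$, a module over $\F_p[u]$ with $\deg u=2$.

\begin{lemma}\label{L25}
Restriction to the fixed set gives $E_{2t}[w^{-1}]\cong R_t[w^{\pm1}]$. We have $\dim R_t\le\dim R_{2t}$, with equality exactly when $E_{2t}$ is free. In that case $R_{2t}=E_{2t}/wE_{2t}$, and reversal acts trivially on $R_{2t}$.

Similarly $\dim L_t\le\dim L_{pt}$. In case of equality, $A_{pt}$ is free and $L_{pt}=A_{pt}/uA_{pt}$.
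\end{lemma}

\begin{proof}
By Lemma \ref{L23} we can replace $(\X,\X^s)$ by $(\X^s,\X^0)$, and likewise on the fixed set. For small $s$, both pairs have the cohomology of the pair of constant curves, which are fixed. Passing a critical value adds finite dimensional equivariant pairs by (\ref{2.2}), and the localization theorem \cite{AP} applies to these. So localization holds for reversal on $\P$, and for $\Z_p\subset S^1$ on $\L$.

Thus $E_{2t}$ has rank $\dim R_t$, and $H^*_{\Z_p}(\L,\L^{pt})$ has rank $2\dim L_t$ over $\F_p[u]$. The latter module is an extension of two copies of $A_{pt}$, by the Gysin sequence with Euler class $pu=0$. So $A_{pt}$ has rank $\dim L_t$. Finally, the Gysin sequences of $w$ and $u$ show that these modules are finitely generated, and that the ordinary dimension equals the rank plus twice the number of cyclic torsion summands.
\end{proof}

In particular, the set where $\dim R_t$ is maximal contains an interval and is invariant under doubling. So it contains arbitrarily long intervals. The same is true for $L_t$.

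\section{The cutting product}

For $(\ga,s)\in\P\times(0,1)$, let $p_1(\ga,s)$ and $p_2(\ga,s)$ be the parts of $\ga$ before and after time $s\tau$. Then $S=S\circ p_1+S\circ p_2$. The two summands extend continuously to $\P\times[0,1]$, and vanish at $s=0$ and $s=1$ respectively.

For $\alpha\in R_a$ and $\beta\in R_b$, the class $p_1^*\alpha\cup p_2^*\beta$ is supported in
$$\{S\circ p_1\ge a,\ S\circ p_2\ge b\}.$$
This set is closed in $\P\times[0,1]$, misses both ends, and projects into $\{S\ge a+b\}$. So the class defines an element of $H^*((\P,\P^{a+b})\times([0,1],\{0,1\}))$. Integrating over the interval gives
$$\alpha\beta\in R_{a+b},\qquad \deg(\alpha\beta)=\deg\alpha+\deg\beta-1.$$
The product commutes with the maps $R_s\to R_t$, and $\overline{\alpha\beta}=\bar\beta\bar\alpha$. It is associative, because both triple products equal the integral over the triangle $\Delta=\{0<s_1<s_2<1\}$ of double cuts. It is bilinear over $H^*(M)$, because all evaluation maps are homotopic.

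For a chord $c$ of action $a$ and $\alpha\in R_a$, let $\alpha(c)\in\F$ be the value of $\alpha$ on a small $i(c)$-disc through $c$ tangent to a negative subspace of the Hessian. Thus $\alpha(c)\ne0$ exactly when $\alpha$ has nonzero image in $C^{i(c)}(c)$.

\begin{lemma}\label{L31}
Let the chord $c$ be the concatenation of chords $c_1,c_2$ of actions $a,b$. Then $i(c)+1\le i(c_1)+i(c_2)$. Suppose that equality holds, and that $\alpha\in R_a$ and $\beta\in R_b$ satisfy $\alpha(c_1)\ne0$ and $\beta(c_2)\ne0$. Then $(\alpha\beta)(c)\ne0$.
\end{lemma}

\begin{proof}
Let $B$ be a small negative disc at $c$ which is a smooth family of smooth curves, and let $s_0$ be the parameter of the junction. Let $\pi_j$ be the coordinate $v_-$ in (\ref{2.2}) at $c_j$, and put $\pi=(\pi_1p_1,\pi_2p_2)$ near $(c,s_0)$ in $B\times(0,1)$.

Suppose that $(v,\sigma)\in\ker d\pi$, and put $v_j=dp_j(v,\sigma)$. The Hessians satisfy $Q_c(v)=Q_{c_1}(v_1)+Q_{c_2}(v_2)$, and both terms on the right are nonnegative. Hence $v=0$ and $v_1\in\ker Q_{c_1}$. Now $v_1$ is $\sigma$ times the variation which prolongs $c_1$ as a solution. This variation changes the final velocity to first order, since $\nabla V\ne0$ on $\partial\Om$. So it is not in the kernel, and $\sigma=0$. Thus $d\pi$ is injective, which proves the inequality.

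In the case of equality, $\pi$ is a local diffeomorphism. The chords $c_j$ are minimal. By (\ref{2.2}), near $c_1$ and $c_2$ the components of $\alpha$ and $\beta$ are nonzero multiples of the pullbacks by $\pi_j$ of the generators of $H^*(\R^{i(c_j)},\R^{i(c_j)}\setminus0)$. The support of $p_1^*\alpha\cup p_2^*\beta$ meets $B\times(0,1)$ only at $(c,s_0)$, because $S<a+b$ on $B\setminus\{c\}$ and $S(p_1(c,s))$ is strictly increasing. Hence $(\alpha\beta)(c)=\alpha(c_1)\beta(c_2)$.
\end{proof}

Extend the Steenrod squares to $\F$ coefficients by $Sq^i(\lambda\alpha)=\lambda^2Sq^i\alpha$. For $\zeta\in\F\setminus\{0\}$ and $\alpha=\sum_q\alpha_q\in R_b$, with $\deg\alpha_q=q$, put
$$\Psi_\zeta\alpha=\sum_{q,i}\zeta^{q-1-i}Sq^i\alpha_q\in R_b.$$
The squares commute with suspension. By the Cartan formula, $\Psi_\zeta$ is therefore multiplicative for our product.

\begin{lemma}[Descent]\label{L32}
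Assume that $\dim R_s$ is maximal at $s=t+b/2$ and at $s=t+b$. Let $\alpha\in R_b$, and suppose that left multiplication by $\alpha^2$ is injective on $R_{2t}$. Then $\dim R_t=\dim R_{2t}$, and for some $\zeta$ left multiplication by $\Psi_\zeta\alpha$ is injective on $R_t$.
\end{lemma}

\begin{proof}
Reversal is trivial on $R_{2t+b}$ by Lemma \ref{L25}. So $\xi\bar\alpha=\alpha\bar\xi$ for $\xi\in R_{2t}$, and the map $\varphi(\xi)=\alpha\xi\bar\alpha=\alpha^2\bar\xi$ is injective.

We lift $\varphi$ to equivariant cohomology. Let $\Z_2$ act on $\Delta$ by $(s_1,s_2)\mapsto(1-s_2,1-s_1)$, and let $p_1,p_2,p_3:\P\times\Delta\to\P$ be the three pieces of a path. The map $p_2$ is equivariant. So is $(p_1,\bar p_3)$, if $\Z_2$ exchanges the factors of $\P\times\P$. Let $N\alpha\in H^*_{\Z_2}((\P,\P^b)^2)$ be Steenrod's external square \cite{StE}. It lifts $\alpha\times\alpha$, and its restriction to the diagonal is $\sum w^{q-i}Sq^i\alpha_q$. Define an $\F[w]$-linear lift of $\varphi$ by
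$$\Phi:E_{2t}\to E_{2t+2b},\qquad \Phi(\xi)=\int_\Delta(p_1,\bar p_3)^*N\alpha\cup p_2^*\xi.$$

The target is free, so $\Phi$ kills torsion. A generator of a torsion summand of $E_{2t}$ would have nonzero image in $R_{2t}$, contradicting the injectivity of $\varphi$. Thus $E_{2t}$ is free and $\dim R_t=\dim R_{2t}$. The map $\Phi$ is injective, since it is injective modulo $w$.

The triangle $\Delta$ is equivariantly the product of its fixed interval and the sign representation, whose Thom class restricts to $w$. On the fixed set of $\P\times\Delta$, a symmetric double cut is a single cut of the first half of the path. Denoting restriction to the fixed set by a vertical bar, we obtain
$$w\,\Phi(\xi)|=\Big(\sum_{q,i}w^{q-i}Sq^i\alpha_q\Big)\cdot\xi|.$$
By localization, multiplication by $\Psi_w\alpha$ is injective on $R_t[w^{\pm1}]$. A nonzero maximal minor of this map stays nonzero at $w=\zeta$ for all but finitely many $\zeta$.
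\end{proof}

\section{Common index jumps for loops and chords}

Let $y$ be a non-parabolic prime closed characteristic of period $\tau$. Let $Q_0$ be the Hessian of the action with fixed time. If $\sigma$ denotes the relative variation of the period, the Hessian of $S$ is
$$Q(v,\sigma)=Q_0(v)-2\sigma\int_0^\tau\big(\langle\dot y,\nabla v\rangle+dV(v)\big)dt+\sigma^2\int_0^\tau|\dot y|^2dt.$$
The pair $(v,\sigma)$ is in its kernel exactly when $\xi=v-\sigma t\dot y$ is a Jacobi field tangent to the energy level. Hence $\nu(y^k)=\dim\ker(P_y^k-I)$.

For $0<\theta<1$, let $\lambda(\theta)$ and $n(\theta)$ be the index and nullity of $Q_0$ on complex fields with $v(t+\tau)=e^{2\pi\sqrt{-1}\theta}v(t)$. We recall the following facts from Bott's theory \cite{Bot,Lon}. We have $n(\theta)=\dim\ker(P_y-e^{2\pi\sqrt{-1}\theta})$. The function $\lambda(\theta)=\lambda(1-\theta)$ is locally constant off the finite set $\Theta_y=\{n>0\}$, and its jumps $d_\theta=\lambda(\theta-)-\lambda(\theta+)$ satisfy $|d_\theta|\le n(\theta)$. At a semisimple multiplier, $\lambda(\theta-)+\lambda(\theta+)=2\lambda(\theta)+n(\theta)$. The next lemma is the corresponding statement at $\theta=0$ for free period.

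\begin{lemma}\label{L41}
$\lambda(0+)=i(y)+\nu(y)/2$.
\end{lemma}

\begin{proof}
Put $\ep=2\pi\theta/\tau$. Every field as above can be written uniquely as $e^{\sqrt{-1}\ep t}(v+\sqrt{-1}\sigma\dot y/\ep)$, where $v$ is periodic and $L^2$-orthogonal to $\dot y$. Since $\dot y\in\ker Q_0$, expansion shows that in the variables $(v,\sigma)$ the form equals $Q+\sqrt{-1}\,\ep B+O(\ep^2)$ in operator norm. Here $B$ is the real skew form
$$B((v,\sigma),(v',\sigma'))=\int_0^\tau\big(\langle v,\nabla v'-\sigma'\dot y\rangle-\langle\nabla v-\sigma\dot y,v'\rangle\big)dt.$$
On $\ker Q$ the integrand is the symplectic product of the Jacobi fields $\xi$ and $\xi'$. It is non-degenerate there, since semisimplicity makes $\ker(P_y-I)$ symplectic. So $\sqrt{-1}B$ has exactly $\nu(y)/2$ negative and $\nu(y)/2$ positive directions on the kernel.
\end{proof}

Decomposition under $\Z_k$ gives $i(y^k)=i(y)+\sum_{0<j<k}\lambda(j/k)$. Let $\hat i(y)=\int_0^1\lambda$ be the mean index. Summing the step function $\lambda$ and using Lemma \ref{L41}, we get
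\begin{equation}\label{4.1}
i(y^k)+\tfrac12\nu(y^k)=k\hat i(y)-\sum_{\theta\in\Theta_y}d_\theta((k\theta)).
\end{equation}

For a brake orbit $x$, the variations of $x_\pm^k$ are the variations of the loop $x^k$ which are even about the starting point. The reflection exchanges the summands $\theta$ and $1-\theta$. On the summand $\theta=1/2$, a field is even about one brake point exactly when it is odd about the other. The reflection is anti-symplectic on the symplectic space $\ker(P_x^k-I)$. Therefore (compare \cite{LiZ})
\begin{equation}\label{4.2}
i(x_\pm^k)=i(x_+^1)+\tfrac12\big(i(x^k)-i(x)\big)\pm e_k,\qquad \nu(x_\pm^k)=\tfrac12\nu(x^k).
\end{equation}
Here $e_k=0$ for odd $k$. For even $k$, $e_k=e(x)$ is half the difference of the indices of the even and odd parts of the summand $1/2$. The same decomposition shows that
\begin{equation}\label{4.3}
i(x_+^1)\le i(x),\qquad i(x_+^1)\le i(x_\pm^k).
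\end{equation}

Applying the inequality of Lemma \ref{L31} to the iterates of a chord, we find $i(x_\pm^k)-1\ge k\hat i(x)/2$. In particular $\lambda(0+)\ge i(x_+^1)\ge1$. So $\hat i(x)>0$, and every chord has index at least two.

\begin{definition}
An {\it $\ep$-jump} consists of a number $T>0$ and of integers $k_y\in K\N$, one for each prime orbit $y$ under consideration, such that $|k_yS(y)-T|<\ep$ and $\|k_y\theta\|<\ep$ for all $\theta\in\Theta_y$. The numbers $k_yS(y)$ are its {\it levels}. Its {\it signs} are the signs of the differences between $k_y\theta$ and the nearest integer, for irrational $\theta$. We let $D_y$ be the integer nearest to $k_y\hat i(y)$, and we let $s_y$ be the sum over the irrational $\theta<1/2$ of $d_\theta$ times the corresponding sign.
\end{definition}

By recurrence of a linear flow on a torus, for every $\ep$ the possible values of $T$ have bounded gaps. This remains true if the $k_y$ must be divisible by a further given integer. Jumps can be added, and the errors add. Subtracting a jump from a much larger and much finer one gives an {\it opposite jump}, in which all signs and all strict inequalities between levels are reversed.

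Fix $l_0$ with $l_0\min_yS(y)>4(C+a_{\min})$. From now on a {\it jump} means an $\ep_0$-jump with $T$ large. Here $\ep_0$ is small enough for the next lemma, and small compared with all nonzero differences of the numbers $lS(y)/2$, $0\le l\le 2l_0$. The lemma is the form of the common index jump theorem \cite{LoZ,DLLW} that we need.

\begin{lemma}\label{L43}
For a jump, with $k=k_y$ or $k=k_x$, and for $1\le l\le l_0$,
\begin{gather}
i(y^k)=D_y+s_y-\tfrac12\nu(y^K),\qquad (i+\nu)(y^{k-l})\le D_y,\label{4.4}\\
(i+\nu)(x_\pm^{2k-l})\le D_x,\label{4.5}\\
i(x_\pm^{2k})=D_x+\tfrac12s_x+c_\pm(x)\ge D_x+1,\label{4.6}\\
i(x_\pm^{2k+l})=D_x+i(x_\pm^l)\ge D_x+2.\label{4.7}
\end{gather}
The constants $c_\pm(x)$ do not depend on the jump.
\end{lemma}

\begin{proof}
Let $g(k)$ be the right side of (\ref{4.1}). For small $\ep_0$ and $j=1,2$ we have $g(jk)=jD_y+s_y$ and $g(jk\pm l)=jD_y\pm g(l)$. Also $\nu(y^{jk\pm l})=\nu(y^l)$. Thus $(i+\nu)(y^{jk-l})=jD_y-i(y^l)$. This gives (\ref{4.4}), and (\ref{4.2}) gives the equalities in (\ref{4.6}) and (\ref{4.7}). The inequalities there follow from $i(x_\pm^{2k})-1\ge k\hat i(x)>D_x-1$ and $i(x_\pm^l)\ge2$. Finally, by (\ref{4.2}) and (\ref{4.3}),
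$$(i+\nu)(x_\pm^{2k-l})=D_x+2i(x_+^1)-i(x)-i(x_\mp^l)\le D_x.\qedhere$$
\end{proof}

The critical modules of these iterates of $y$ lie in degrees within a fixed distance of $D_y$. For small $\ep_0$, $D_y$ is the integer nearest to $T\hat i(y)/S(y)$. Consequently:

\smallskip
{\bf (D)} {\it Any two of the numbers $D_y$ are either equal, or differ by an amount which tends to infinity with $T$.}

\section{The rank one theorem}

\begin{theorem}\label{T51}
Under the hypotheses of Theorem \ref{T3}, $\dim R_t=1$ for every $t>0$, and $\Om$ has the mod $2$ cohomology of a point.
\end{theorem}

Consider a jump of the brake orbits, with distinct levels $b=b_1<\dots<b_r$. Let $F^j$ be the image of $R_{b_j}$ in $R_b$, and put $F^{r+1}=0$. Call $x_\pm^{2k_x}$ a {\it lowest chord} if its index is $D_x+1$.

\begin{lemma}\label{L52}
$R_b$ vanishes outside the degrees $D_x+1$. An element of $F^j$ lies outside $F^{j+1}$ if and only if it is the image of some $\alpha\in R_{b_j}$ with $\alpha(c)\ne0$ for a lowest chord $c$ of action $b_j$.
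\end{lemma}

\begin{proof}
Let $\xi\in R_b$ be nonzero of degree $q$. By Lemma \ref{L22} it maps to zero in $R_{b-C}$. So $C^{q-1}(y_\pm^{2k_y-l})\ne0$ for some brake orbit $y$ and some $1\le l\le l_0$, and $q\le D_y+1$ by (\ref{4.5}). Let $s<b+C$ be the largest number such that $\xi$ lifts to $R_s$. By (\ref{2.3}), a lift has nonzero image in $C^q(c)$ for a chord $c=x_\pm^{2k_x+l'}$ of action $s$, with $0\le l'\le l_0$. By (D), $D_x=D_y$. Then (\ref{4.6}) and (\ref{4.7}) force $l'=0$ and $q=i(c)=D_x+1$. Applied to homogeneous components, this proves the first claim and the ``only if'' part.

Conversely, suppose that $\alpha(c)\ne0$ for a lowest chord $c$ of $x$, and that the image of $\alpha$ is in $F^{j+1}$. Subtract a class coming from a higher level, which does not change $\alpha(c)$. We may then assume that $\alpha$ maps to zero in $R_b$. So its component of degree $D_x+1$ comes from $H^{D_x}(\P^{b_j},\P^b)$. This group vanishes by (\ref{4.6}) and (D), a contradiction.
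\end{proof}

\begin{proof}[Proof of Theorem \ref{T51}]
Let $m=\max_t\dim R_t$.

{\bf Step 1.} {\it Choice of two jumps.} Take a sequence of jumps with errors tending to zero, such that $\dim R_t=m$ whenever $|t-T/2|\le a_{\min}+1$. This is possible by the remark after Lemma \ref{L25}. Call a lowest chord $c$ {\it active} if $\alpha(c)\neq0$ for some $\alpha\in R_{S(c)}$. After passing to a subsequence, the following data are the same for all these jumps: the signs, the weak ordering of the orbits by level, and the set of pairs $(x,\pm)$ giving active chords.

Fix one of them, with error less than $\ep_0/2$ and levels $b'=b'_1<\dots<b'_r$. Choose a power of two $N$ with $t_0=b'/N\le a_{\min}$. Then choose a much later one, with levels $b=b_1<\dots<b_r$. We require that $N(b_r-b_1)$ be smaller than every $b'_{j+1}-b'_j$, and that the first jump plus $N$ times the second be a jump. This third jump has levels $b'_j+Nb_j$. All three jumps have the same signs. So by (\ref{4.6}) their lowest chords correspond.

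{\bf Step 2.} {\it For some $\beta\in R_b$, multiplication by $\beta^N$ is injective on $R_{b'}$.} Since $\F$ is infinite, there is $\beta_j\in R_{b_j}$ which is nonzero on all active chords of action $b_j$. Consider $\beta=\sum_jz_j\beta_j\in R_b$, with $z_j\in\F$. Since
$$b'_{j-1}+Nb_{j-1}<b'_j+Nb\le b'_j+Nb_j,$$
multiplication by $\beta^N$ respects the filtrations $F^j$ of $R_{b'}$ and $R_{b'+Nb}$. The induced maps on $F^j/F^{j+1}$ depend polynomially on $(z_1,\dots,z_r)$.

We claim that the $j$-th map is injective for $\beta=\beta_j$. By Lemma \ref{L52}, a nonzero element of $F^j/F^{j+1}$ is represented by some $\alpha\in R_{b'_j}$ which is nonzero on an active chord $x_\pm^{2k'_x}$. The class $\beta_j$ is nonzero on $x_\pm^{2k_x}$. The chords $x_\pm^{2k'_x+2lk_x}$, $0\le l\le N$, have index $D'_x+lD_x+1$. So Lemma \ref{L31} applies $N$ times, and shows that $\beta_j^N\alpha$ is nonzero on a lowest chord of the third jump. The claim follows from Lemma \ref{L52}.

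Each of the $r$ maps is therefore injective on a nonempty Zariski open set of parameters. A point in the intersection of these sets gives the required $\beta$.

{\bf Step 3.} {\it Descent.} We have $\dim R_{Nt_0}=m$. For every $j\ge0$, the dimension is also $m$ at $2^j(t_0+b/2)$ and at $2^j(t_0+b)$. Suppose that $\beta^{2^{j+1}}$ acts injectively on $R_{2^{j+1}t_0}$. Apply Lemma \ref{L32} with $\alpha=\beta^{2^j}$. It shows that $\dim R_{2^jt_0}=\dim R_{2^{j+1}t_0}$, and that $(\Psi_\zeta\beta)^{2^j}$ acts injectively on $R_{2^jt_0}$. Replace $\beta$ by $\Psi_\zeta\beta$ and continue downwards. We conclude that $\dim R_{t_0}=m$, and that some $\beta\in R_b$ acts injectively on $R_{t_0}$.

{\bf Step 4.} {\it The rank.} Suppose that $\omega\in H^j(M;\F)$ is nonzero, with $0<j\le n$. By (\ref{2.1}) and Lefschetz duality, $\omega\xi\ne0$ for some $\xi\in R_{t_0}$. Then $(\omega\beta)\xi=\beta(\omega\xi)\ne0$. But $\omega\beta\in R_b$ lies in the degrees $D_x+1+j$, so it vanishes by Lemma \ref{L52} and (D). This contradiction shows that $\Om$ has the cohomology of a point. Hence $m=1$ by (\ref{2.1}). Finally $\dim R_t\ge\dim R_{t/2^j}=1$ for large $j$.
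\end{proof}

\section{Proofs of Theorem 1.2 and Theorem 1.3}

Let $h(t)$ be the degree of a generator $g_t$ of $R_t$. By Lemma \ref{L25}, $E_{2t}$ is free on a lift $\tilde g_{2t}$ of $g_{2t}$. This lift restricts on the fixed set to a nonzero multiple of $w^{h(2t)-h(t)}g_t$. So $h(2t)\ge h(t)$, and by (\ref{2.1}),
\begin{equation}\label{6.1}
h(t)\ge h(0+)=n+1.
\end{equation}

By (\ref{2.3}), the critical modules at a level $t$ have total dimension $0$ or $2$. In the first case $h(t+)=h(t)$. In the second case $R_t$ injects into their sum, and their degrees are $h(t)$ and $h(t+)-1$. We then call $t$ {\it essential}. By Lemma \ref{L24}(ii), both classes belong to the chords of a single brake orbit, which we say {\it carries} $t$.

\begin{lemma}\label{L61}
Let $k=2^jk_0$ with $k_0$ odd, and suppose that both $C^*(x_\pm^k)$ have dimension one. Then so do $C^*(x_\pm^l)$ for $l=k_0,2k_0,\dots,k$. Let $q_\pm(l)$ be their degrees. If $q_+(l)\ge q_-(l)$ for all these $l$, then $h(ka_x)=q_+(k)$ and $h(ka_x+)\le h(ka_x)+1$.
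\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{L24}(ii). We show by induction that $g_{la_x}$ has nonzero image in $C^*(x_+^l)$. For $l=k_0$ this holds because $g_{la_x}$ is invariant under reversal, which exchanges the two chords.

Assume it for $l$, and put $t=la_x$. Restricting to the fixed set, we see that $\tilde g_{2t}$ is nonzero in the equivariant critical module of $x_+^{2l}$. That module is free on a generator of degree $q_+(2l)$. Hence $h(2t)\ge q_+(2l)$. Since $h(2t)$ is one of the numbers $q_\pm(2l)$, equality holds. So $\tilde g_{2t}$ maps to a generator, which completes the induction. Finally $h(ka_x+)=q_-(k)+1$.
\end{proof}

\begin{lemma}\label{L62}
For any jump, the orbits carrying its essential levels have a common value $D$ of $D_x$. Across the levels of the jump, $h$ changes from $D+1$ to $D+n+1$.
\end{lemma}

\begin{proof}
The initial value has the form $D_x+1$ by Lemma \ref{L52}. The critical modules at consecutive essential levels have a pair of adjacent degrees. So by (D) the same number $D$ occurs throughout the jump, and also at the first essential level after it.

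Let $la_x$ be the smallest essential level. It is at most $C+a_{\min}$ by Lemma \ref{L22}. By Lemma \ref{L24}(i) and (\ref{4.7}), the first essential level after the jump is $(2k_x+l)a_x$, and its critical modules are those at $la_x$ shifted by $D$.

If $t$ is either of these two levels, then $t/2$ is not essential. This is clear for $t=la_x$. For the other level, Lemma \ref{L24}(ii) shows that $t/2$ could only be carried by $x$, with $l$ even. Then $la_x/2$ would be essential by Lemma \ref{L24}(i), which is false. By localization, $E_{t+}\to E_t$ is therefore injective. It vanishes modulo $w$, so $h(t+)>h(t)$. Thus $h(t)$ is the smallest degree in the critical modules at $t$. Hence $h((2k_x+l)a_x)=D+h(la_x)=D+n+1$.
\end{proof}

\begin{lemma}\label{L63}
Let $x$ and $x'$ carry the first and the last essential level of a jump. Both are irrationally elliptic, and $e(x)=e(x')=0$. Moreover $s_x=-(n-1)$ and $s_{x'}=n-1$, and $h$ increases by one at each of these two levels.
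\end{lemma}

\begin{proof}
Put $k=k_x$. One chord, say $x_-^{2k}$, has $C^{D+1}\ne0$. By (\ref{4.6}) it is minimal of index $D+1$. So both chords have one dimensional critical modules, and $e(x)\ge0$ by (\ref{4.2}) and (\ref{4.6}). All successive halves of $x_-^{2k}$ are minimal by Lemma \ref{L24}(i). For these iterates,
$$q_-(l)=i(x_-^l)\le i(x_+^l)\le q_+(l).$$
Lemma \ref{L61} gives $q_+(2k)=D+1$. Thus both chords are minimal of index $D+1$, and $e(x)=0$. By Lemma \ref{L24}(i) and (\ref{4.2}), in every jump the two chords of $x$ are minimal and have equal indices. So $h$ increases by one at the level of $x$ in every jump.

Now take an opposite jump, with data $k^*$ and $D^*$. The same orbits carry its essential levels, in the reverse order, so $x$ comes last. By Lemma \ref{L62}, $i(x_\pm^{2k^*})=D^*+n$. Comparing the two jumps in (\ref{4.6}), we obtain $s_x=-(n-1)$. Since $|d_\theta|\le n(\theta)$, the multipliers with irrational $\theta<1/2$ have at least $n-1$ independent eigenvectors. Together with their conjugates these form a basis. So $x$ is irrationally elliptic.

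The orbit $x'$ comes first in the opposite jump, so the same argument applies to it with the signs reversed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Part (i) is contained in Theorem \ref{T51}. In (ii), the chords $x_\pm^1$ are non-degenerate and have equal indices. So $i(x)\ge i(x_+^1)=h(a_x)\ge n+1$, by (\ref{4.3}) and (\ref{6.1}).

Each brake orbit carries at most one level of a jump, and $h$ increases by $n$ across the jump. The orbits $x,x'$ of Lemma \ref{L63} are distinct, since $s_x\ne s_{x'}$. They account for an increase of two. So a third orbit is needed when $n\ge3$. This proves (iii).

For (iv) it suffices to show that $h$ increases by at most one at each essential level $ka_x$. We verify the hypotheses of Lemma \ref{L61}, after exchanging the signs if necessary.

Suppose that no multiplier of $x$ is a root of unity of even order. Then the nullity does not change along $k_0,2k_0,\dots,k$. By Lemma \ref{L24}(i) and reversal at $k_0$, all the critical modules of these chords agree up to the shift by the index. So they have dimension one, and $q_+(l)-q_-(l)=2e_l$ does not change sign.

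In the other case all chords of $x$ have nullity at most one. Their critical modules have dimension at most one, and so exactly one along $k_0,2k_0,\dots,k$. The difference $q_+-q_-$ is zero at $k_0$. At the even iterates it equals the integer $2e(x)$ while the nullity is zero. Once the nullity is one, it has a fixed value within distance one of $2e(x)$, by Lemma \ref{L24}(i). Again it does not take both signs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that there are finitely many prime closed characteristics. The statement on ellipticity is then Theorem \ref{T3}(iii). We now use jumps of all prime closed characteristics.

Fix an $\ep_0/2$-jump, and a prime $p$ larger than all its numbers $k_y$. Add to it an $\ep_0/2$-jump whose numbers $k_y$ are divisible by $p$. By the remark after Lemma \ref{L25}, we can arrange that $\dim L_{t/p}$ is maximal for $|t-T|\le1$, where $T$ belongs to the sum. Thus we have a jump with $p\nmid k_y$ for every $y$, around which $A_t$ is free and $L_t=A_t/uA_t$.

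Let $t$ be a level of this jump, and put $W_t=H^*_{S^1}(\L^{t+},\L^t;\F_p)$. It is the sum of the equivariant critical modules of the circles $S^1\cdot y^{k_y}$ at this level. The class $u$ vanishes on a tubular neighbourhood of such a circle, since $H^2(B\Z_{k_y};\F_p)=0$. So $uW_t=0$. Since $A_{t+}$ is free, we obtain an exact sequence
\begin{equation}\label{6.2}
0\to A_{t+}\to A_t\to W_t\to0.
\end{equation}
It has two consequences:

(a) If $W_t^q\ne0$, then $L_t^q\ne0$.

(b) If $L_{t+}^q\ne0$ and $L_t^q=0$, then $W_t^{q-2}\ne0$.

\noindent Indeed, (a) holds because $A_t\to W_t$ factors through $L_t$. If the conclusion of (b) failed, we would have $A_{t+}^q\subset A_t^q=uA_t^{q-2}=uA_{t+}^{q-2}$, and so $L_{t+}^q=0$.

Let $x,x'$ be the brake orbits of Lemma \ref{L63}. By (\ref{4.4}), their iterates in the jump are non-degenerate loops of indices $D-n+1$ and $D+n-1$. Since $e(x')=0$, the number $\lambda(1/2)$ of $x'$ is even. So the isotropy group preserves the orientation of its negative space, and $x'$ contributes to $W_t^{D+n-1}$ at its level $t$.

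Start at this level and move down through the levels of the jump, using (a) and (b). We find strictly decreasing levels at which $W$ is nonzero in the degrees
$$D+n-1,\ D+n-3,\ \dots,\ q,$$
and such that $L_b^q\ne0$ at the lowest level $b$ of the jump. By Lemma \ref{L22}, some $y^{k_y-l}$ with $1\le l\le l_0$ has a nonzero critical module in degree $q-1$. By (D) we have $D_y=D$, and (\ref{4.4}) gives $q-1\le D+1$.

The list therefore has at least $[n/2]$ terms, and its first $[n/2]$ degrees are at least $D+1$. Each prime closed characteristic occurs at only one level of the jump, so these terms come from $[n/2]$ distinct orbits. None of them is $x$, which contributes only in degree $D-n+1$. Hence there are at least $[n/2]+1$ geometrically distinct closed characteristics.
\end{proof}

\begin{thebibliography}{DLLW}

\bibitem[AP]{AP} C. Allday and V. Puppe, {\it Cohomological Methods in Transformation Groups}. Cambridge Univ. Press, 1993.

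\bibitem[Bol]{Bol} S. Bolotin, Libration motions of natural dynamical systems. {\it Vestnik Moskov. Univ. Ser. I Mat. Mekh.} (1978), no. 6, 72--77.

\bibitem[Bot]{Bot} R. Bott, On the iteration of closed geodesics and the Sturm intersection theory. {\it Comm. Pure Appl. Math.} 9 (1956), 171--206.

\bibitem[Cha]{Cha} K. C. Chang, {\it Infinite Dimensional Morse Theory and Multiple Solution Problems}. Birkh\"auser, 1993.

\bibitem[CGG1]{CGG1} E. \c Cineli, V. Ginzburg and B. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures. arXiv:2410.13093.

\bibitem[CGG2]{CGG2} E. \c Cineli, V. Ginzburg and B. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry. arXiv:2611.17542.

\bibitem[DLLW]{DLLW} H. Duan, H. Liu, Y. Long and W. Wang, Generalized common index jump theorem with applications to closed characteristics on star-shaped hypersurfaces and beyond. arXiv preprint, 2022.

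\bibitem[FZ]{FZ} Z. Fan and Z. Zhao, Multiple closed characteristics on compact star-shaped hypersurfaces under mean index conditions. arXiv:2611.30783.

\bibitem[GL1]{GL1} R. Gao and X. Li, Rank-one filtered wrapped Floer homology with applications to the multiplicity of brake orbits. arXiv:2612.40146.

\bibitem[GL2]{GL2} R. Gao and X. Li, Multiplicity and stability of brake orbits: a Floer-theoretic approach via localization. arXiv:2612.40456.

\bibitem[GGP1]{GGP1} R. Giamb\`o, F. Giannoni and P. Piccione, Multiple brake orbits in $m$-dimensional disks. arXiv:1503.05805.

\bibitem[GGP2]{GGP2} R. Giamb\`o, F. Giannoni and P. Piccione, Multiple orthogonal geodesic chords and a proof of Seifert's conjecture on brake orbits. arXiv:2002.09687.

\bibitem[GoH]{GoH} M. Goresky and N. Hingston, Loop products and closed geodesics. {\it Duke Math. J.} 150 (2009), 117--209.

\bibitem[GrM]{GrM} D. Gromoll and W. Meyer, On differentiable functions with isolated critical points. {\it Topology} 8 (1969), 361--369.

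\bibitem[LiZ]{LiZ} C. Liu and D. Zhang, Seifert conjecture in the even convex case. {\it Comm. Pure Appl. Math.} 67 (2014), 1563--1604.

\bibitem[Lon]{Lon} Y. Long, {\it Index Theory for Symplectic Paths with Applications}. Birkh\"auser, 2002.

\bibitem[LoZ]{LoZ} Y. Long and C. Zhu, Closed characteristics on compact convex hypersurfaces in $\R^{2n}$. {\it Ann. of Math.} 155 (2002), 317--368.

\bibitem[Sed]{Sed} P. Seidel, The equivariant pair-of-pants product in fixed point Floer cohomology. {\it Geom. Funct. Anal.} 25 (2015), 942--1007.

\bibitem[Sei]{Sei} H. Seifert, Periodische Bewegungen mechanischer Systeme. {\it Math. Z.} 51 (1948), 197--216.

\bibitem[She]{She} E. Shelukhin, On the Hofer--Zehnder conjecture. {\it Ann. of Math.} 195 (2022), 775--839.

\bibitem[StE]{StE} N. Steenrod and D. Epstein, {\it Cohomology Operations}. Princeton Univ. Press, 1962.

\end{thebibliography}

\end{document}
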